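\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newenvironment{dfn}{\medskip\refstepcounter{thm}\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof}:\ }{\hfill$\square$\medskip}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\SU{{\rm SU}}
\def\G{{\rm G}}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Sing{\mathop{\rm Sing}\nolimits}
\def\spt{\mathop{\rm spt}\nolimits}
\begin{document}
\title{Calibrated Currents in $\R^7$ and $\C^m$\\ with Prescribed Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the \emph{singular sets} of area-minimizing currents in Euclidean space. By Almgren's theorem \cite{Alm,DS}, the singular set of such a current of dimension $m$ has Hausdorff dimension at most $m-2$. We ask which sets occur, and answer the question for $m=3$ among the compact subanalytic subsets of $\R^7$. Our basic examples are \emph{ruled} calibrated 3-folds, which have the form
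\begin{equation*}
M=\{r\phi(\sigma)+\psi(\sigma):\sigma\in\Sigma,\ r\in\R\}
\end{equation*}
for a surface $\Sigma$, a map $\phi$ to the unit sphere and a vector-valued map $\psi$.

Much is known if the ambient metric may be chosen. Liu \cite{Liu1}, building on ideas of De Lellis and Bryant, proved that every finite graph is the singular set of a calibrated 3-fold for a suitable smooth metric on a 6-manifold. Simon \cite{Simon} and Liu \cite{Liu2} obtained fractal singular sets, for stable hypersurfaces and for area-minimizing currents respectively. In each case the metric is built to fit the example, which leaves open the problem of realizing graphs for the Euclidean metric. There the known examples include cones, complex varieties, perturbations of cones and cylinders \cite{CHS,MP}, and special Lagrangians with several isolated singularities \cite{DG}. We know of no earlier Euclidean example whose singular set is a compact line segment. The difficulty is that smooth minimal sheets are real analytic, so a curve along which two of them meet cannot have an endpoint.

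Our method comes from Lotay's work on 2-ruled Cayley 4-folds \cite{Lotay2} and its 3-dimensional counterparts \cite{Joyce3,Lotay1}. There the calibrated condition splits into an evolution equation for the rulings and a \emph{linear} one for $\psi$. These equations remain regular where the initial data fail to be immersed. We may therefore start from a curve $\psi$ which stops and retraces its path. This produces endpoints, and the remaining task is to exclude all other singularities.

We fix conventions in \S\ref{calib}, and in \S\ref{ruled} we solve the equations for a ruled associative 3-fold through a given analytic curve.

The main result, Theorem \ref{main}, is proved in \S\ref{prescribe}. It says that \emph{a compact subanalytic subset of $\R^7$ is the singular set of an area-minimizing 3-current with real analytic boundary if and only if it has dimension at most one}. We then allow the rulings to bend. Theorem \ref{ball} realizes every finite graph without isolated vertices by an associative 3-fold which has connected regular set and is bounded by a single analytic 2-sphere. Theorem \ref{domain} realizes every compact analytic domain in $\R^{m-2}$ by a special Lagrangian (SL) $m$-fold in $\C^m$.

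In \S\ref{exs} we write down a semialgebraic SL 3-fold in $\C^3$, without boundary, whose singular set is exactly a line segment. Using it we realize every polygonal graph by a compact SL 3-fold in $\C^3$, and by an associative 3-fold \emph{without boundary} in $\R^7$.

Several ingredients are borrowed. The ruled 3-folds of \S\ref{ruled} are the line bundles over minimal surfaces in $\R^4$ of \cite{IKM}, twisted as in \cite{KL}. The example in \S\ref{exs} is a twisted normal bundle, in the sense of Borisenko \cite{Bor}, of Henneberg's classical surface. The general evolution equations of \S\ref{folds} are due to Joyce \cite{Joyce1} and Lotay \cite{Lotay1}, and points where SL solutions fail to be immersed were studied in \cite{Joyce2}. Making a singular curve from two calibrated sheets is already the strategy of \cite{Liu1}.

We do not decide whether fractal singular sets occur in Euclidean space, nor whether all polyhedra of dimension two or more do.

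\section{Calibrated Currents in $\R^7$ and $\C^m$}\label{calib}

Our reference for calibrations is \cite{HL}. The metric $g$ is always Euclidean.

\begin{dfn}
On $\R^7$ let
\begin{equation*}
\varphi=dx_{123}+dx_{145}+dx_{167}+dx_{246}-dx_{257}-dx_{347}-dx_{356}.
\end{equation*}
On $\C^m$ let $\omega$ be the K\"ahler form and $\Omega=dz_1\wedge\dots\wedge dz_m$. We write $(\R^n,\eta)$ for either $(\R^7,\varphi)$, with $m=3$, or $(\C^m,\Im\Omega)$, with $m\geq3$. The $m$-form $\eta$ is a calibration, and what it calibrates is called \emph{associative} or \emph{special Lagrangian} respectively. The \emph{cross product} is defined by
\begin{equation*}
g(v_1\times\dots\times v_{m-1},w)=\eta(v_1,\dots,v_{m-1},w).
\end{equation*}
\end{dfn}

With $z_1=x_2+ix_3$, $z_2=x_4+ix_5$ and $z_3=i(x_6+ix_7)$ we have $\varphi=dx_1\wedge\omega+\Im\Omega$. Thus SL 3-folds in $\C^3\subseteq\R^7$ are associative, and the two cross products agree on pairs $v,w\in\C^3$ with $\omega(v,w)=0$.

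We use the following standard facts. Let $v_1,\dots,v_{m-1}$ be linearly independent, with $\omega$ vanishing on their span in the SL case. Then their cross product is nonzero and orthogonal to them, and it completes them to an oriented basis of the unique calibrated plane containing them.

For $m=3$, the group $\G_2$ or $\SU(3)$ is transitive on unit vectors. The stabilizer of $e\neq0$ is transitive on the set $\mathcal P_e$ of calibrated planes containing $e$, which has dimension 4 or 2 respectively. In the associative case this stabilizer is also transitive on the unit sphere in $e^\perp$, and the set of all associative planes has dimension 8.

If $A\subseteq\R^7$ is an associative plane, then $A\times A\subseteq A$ and $A\times A^\perp\subseteq A^\perp$. For a unit vector $a\in A$, the map $v\mapsto a\times v$ is an orthogonal complex structure on $A^\perp$. For a unit vector $v\in A^\perp$, the map $a\mapsto a\times v$ is an isometry from $A$ onto $A^\perp\cap v^\perp$. Finally,
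\begin{equation}\label{cliff}
b\times(a\times v)=(a\times b)\times v\qquad\text{for orthogonal $a,b\in A$ and $v\in A^\perp$.}
\end{equation}
By $\G_2$-invariance, it is enough to check these statements on coordinate vectors, with $a,b,v$ in the directions $x_1,x_2,x_4$.

\begin{dfn}
The \emph{singular set} $\Sing T$ of an area-minimizing $m$-current $T$ consists of the points of $\spt T\setminus\spt\partial T$ near which $\spt T$ is not a smooth embedded $m$-fold. We say that $T$ has \emph{real analytic boundary} if $\partial T$ is a compact, embedded, real analytic submanifold with multiplicity one.

A smooth map $u$ from an oriented $m$-manifold to $\R^n$ is \emph{calibrated} if it is an immersion on a dense set and $u^*\eta$ is the induced volume form there.
\end{dfn}

\begin{prop}\label{criterion}
Let $u:W\to\R^n$ be a proper calibrated map, and let $K\subseteq\R^n$ be a closed set disjoint from $u(\partial W)$. Suppose that $u$ is an injective immersion on $W\setminus u^{-1}(K)$. Suppose also that each point of a dense subset of $K$ has two preimages at which $u$ is an immersion with different tangent planes. Then $T=u_\#[W]$ is area-minimizing and $\Sing T=K$.
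\end{prop}

\begin{proof}
The current $T$ is calibrated, hence area-minimizing, and its support is $u(W)$. Over $\R^n\setminus K$ the map $u$ is a proper injective immersion, hence an embedding. A smooth $m$-fold cannot contain two $m$-dimensional sheets with different tangent planes at a common point. As $\Sing T$ is relatively closed, it equals $K$.
\end{proof}

\begin{prop}\label{planes}
Let $m=3$ and let $e,e'$ be linearly independent. Then $\Pi\cap\Pi'=0$ for almost every $(\Pi,\Pi')\in\mathcal P_e\times\mathcal P_{e'}$.
\end{prop}

\begin{proof}
If $\Pi\cap\Pi'$ contains $e$ or $e'$, then one of the two planes is determined. If it contains another line, that line determines both planes. In the associative case the line has $6<8$ parameters. In the SL case it is $\omega$-orthogonal to $e$ and $e'$, so it has $3<4$ parameters.
\end{proof}

We also need two results from \cite{BM}, the first being Hironaka's uniformization theorem.

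\begin{thm}\label{suban}
A compact subanalytic set is the image of a compact real analytic manifold of the same dimension under a real analytic map. A relatively compact semianalytic set has finitely many connected components.
\end{thm}

\section{Ruled Associative 3-folds}\label{ruled}

Let $C$ be a finite disjoint union of copies of $\R/2\pi\Z$, with coordinate $s$. Let $S_\epsilon=C\times(-\epsilon,\epsilon)$, with holomorphic coordinate $\sigma=s+it$, and identify $C$ with $\{t=0\}$. We use the same symbol for a real analytic map on $C$ and for its holomorphic extension, and we extend $g$ and $\times$ complex bilinearly to $\R^7\otimes\C$.

The equations below are those of \cite{Lotay1}. They are the case of the 2-ruled Cayley equations of \cite{Lotay2} in which one of the two ruling directions is constant.

\begin{prop}\label{evolve}
Let $A$ be an associative plane. Let $\gamma:C\to\R^7$ and $\nu:C\to A$ be real analytic, with $|\nu|=1$ and $\nu'$ nowhere zero. For small $\epsilon>0$ there are real analytic maps $\phi:S_\epsilon\to A$ and $\psi:S_\epsilon\to\R^7$ with $|\phi|=1$ and
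\begin{equation}\label{ruledeq}
\phi_t=\phi\times\phi_s,\qquad\psi_t=\phi\times\psi_s,\qquad\phi|_C=\nu,\qquad\psi|_C=\gamma.
\end{equation}
The map $u(r,s,t)=r\phi+\psi$ is calibrated, and it is an immersion exactly where $u_s\notin\R\phi$. If $\beta$ and $Y$ are the components of $\gamma$ and $\psi$ in $A^\perp$, then
\begin{equation}\label{bjorling}
Y(\sigma)=\Re\beta(\sigma)+\frac1{2i}\int_{\bar\sigma}^{\sigma}\nu\times\beta'\,d\zeta,
\end{equation}
where the integral is along the vertical segment.
\end{prop}

\begin{proof}
The Cauchy--Kowalevsky Theorem gives $\phi$, with values in $A$, and then $\psi$. Since $\phi_t\perp\phi$ we have $|\phi|=1$. Moreover $u_t=u_r\times u_s$, and $u_s\notin\R\phi$ for $t=0$ and large $r$. This proves the assertions about $u$.

We have $Y_t=\phi\times Y_s$, and so $Y_s=-\phi\times Y_t$. By \eqref{cliff},
\begin{equation*}
Y_{ss}+Y_{tt}=(\phi\times\phi_s)\times Y_s-\phi_s\times(\phi\times Y_s)=0.
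\end{equation*}
Both sides of \eqref{bjorling} are therefore harmonic. On $C$ both have value $\beta$ and $t$-derivative $\nu\times\beta'$, so they are equal.
\end{proof}

Equation \eqref{bjorling} is Bj\"orling's formula for a minimal surface in $A^\perp\cong\R^4$. Note that $Y$ is also the component of $u$ in $A^\perp$. Hence two different rulings can only meet over a double point of $Y$.

\section{Prescribing the Singular Set}\label{prescribe}

\subsection{Generic Rulings}

If $\beta$ retraces its path, then $Y$ has a curve of double points on $C$. We show that the rulings can be chosen so that it has no others.

\begin{prop}\label{generic}
Let $\beta:C\to A^\perp$ be real analytic and nonconstant on each circle. There exist $\epsilon>0$ and a real analytic embedding $\nu$ of $C$ in an open hemisphere of the unit sphere of $A$, such that the map $Y$ in \eqref{bjorling} has the following properties on $S_\epsilon$.
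\begin{itemize}
\item[\rm(a)] $dY\neq0$ away from $C$.
\item[\rm(b)] If $\sigma\neq\sigma'$ and $Y(\sigma)=Y(\sigma')$, then $\sigma,\sigma'\in C$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\tau>0$ so that $\beta$ is holomorphic near $\bar S_\tau$ and all zeros of $g(\beta',\beta')$ in $\bar S_\tau$ lie on $C$. Let $B$ be the separable real Banach space of continuous maps $\bar S_\tau\to\C^2$ which are holomorphic on $S_\tau$ and real on $C$. In an orthonormal basis of $A$ put
\begin{equation*}
n(a)=\frac{(1-a_1^2-a_2^2,\ 2a_1,\ 2a_2)}{1+a_1^2+a_2^2}\,.
\end{equation*}
This is holomorphic on the unit ball of $\C^2$, and it maps the real unit disc diffeomorphically to an open hemisphere.

Let $\mathcal O\subseteq B$ be the open set of $a$ such that $\sup|a|<1$ and $a|_C$ is an embedding. It is nonempty, as we may map the components of $C$ to small disjoint round circles. For $a\in\mathcal O$ define $Y_a$ on $S_\tau$ by \eqref{bjorling}, with $\nu=n(a)$. The holomorphic map
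\begin{equation*}
\Theta=(Y_a)_s-i(Y_a)_t=\beta'-i\,\nu\times\beta'
\end{equation*}
satisfies $g(\Theta,\beta')=g(\beta',\beta')$. Thus $\Theta\neq0$ away from $C$, which is (a).

Let $P=\{(\sigma,\sigma')\in S_\tau\times S_\tau:\sigma\notin C,\ \sigma'\neq\sigma\}$. We claim that the smooth map
\begin{equation*}
F:\mathcal O\times P\to A^\perp,\qquad F(a,\sigma,\sigma')=Y_a(\sigma)-Y_a(\sigma'),
\end{equation*}
is a submersion. Suppose that $c\in A^\perp$ is orthogonal to the image of $dF$ at some point. Put $G_k=g(c,\partial_kn(a)\times\beta')$ for $k=1,2$. Varying $a_k$ gives
\begin{equation}\label{vary}
\int_{\bar\sigma}^{\sigma}G_kb\,d\zeta-\int_{\bar\sigma'}^{\sigma'}G_kb\,d\zeta=0
\end{equation}
whenever $b$ is a real trigonometric polynomial on each cylinder. Choose $\tau'<\tau$ with $\sigma,\sigma'\in S_{\tau'}$. By complex linearity and Fourier expansion, \eqref{vary} holds for every holomorphic $b$ on $S_{\tau'}$.

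Let $S$ be the component of $S_{\tau'}$ containing $\sigma$, and suppose that $G_k\not\equiv0$ on $S$. Then $G_k$ has finitely many zeros in $S$. By Hermite interpolation there is a complex trigonometric polynomial $h$ on $S$ such that $h'/G_k$ is holomorphic, $h(\sigma)=1$, and $h=0$ at those of $\bar\sigma,\sigma',\bar\sigma'$ which lie in $S\setminus\{\sigma\}$. Take $b=h'/G_k$ on $S$ and $b=0$ elsewhere. Since $\bar\sigma\neq\sigma$ and $\sigma'\neq\sigma$, the left side of \eqref{vary} equals 2 if $\bar\sigma'=\sigma$, and 1 otherwise. This is a contradiction, so $G_1=G_2=0$ on $S$.

At a point of $C\cap S$ where $\beta'\neq0$, the vector $c$ is thus orthogonal to $v\times\beta'$ for all $v\in A$ with $v\perp\nu$. Hence $c$ lies in the span of $\beta'$ and $\nu\times\beta'$, and consequently
\begin{equation*}
|c|^2\,\Theta=g(\Theta,c)\,(c-i\,\nu\times c).
\end{equation*}
Both sides are holomorphic, so this holds throughout $S$. Varying $\sigma$ in $F$ gives $g(\Theta(\sigma),c)=0$. As $\Theta(\sigma)\neq0$, we get $c=0$, and the claim follows.

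The projection $F^{-1}(0)\to\mathcal O$ is therefore a smooth Fredholm map, and by the Sard--Smale Theorem \cite{Smale} it has a regular value $a$. Since $\dim P=\dim A^\perp=4$, the zeros of $F(a,\cdot,\cdot)$ in $P$ are isolated. Those in $\bar S_{\tau/2}\times\bar S_{\tau/2}$ form a relatively compact semianalytic subset of $S_\tau\times S_\tau$, which is finite by Theorem \ref{suban}. Each has $\sigma\notin C$, so none lies in $S_\epsilon\times S_\epsilon$ when $\epsilon$ is small. This proves (b).
\end{proof}

\subsection{Folds}\label{folds}

Proposition \ref{generic} is all that we need for Theorem \ref{main}. To obtain connected examples, and examples of higher dimension, we keep the equation $u_t=u_r\times u_s$ but no longer require $u$ to be affine in $r$.

Let $N\subseteq\R^{m-2}\times\R$ be open, with coordinates $(x,s)$. Let $u_0:N\to\R^n$ be real analytic and an immersion on a dense set. In the SL case suppose that $u_0$ takes values in $\R^m\subseteq\C^m$. The Cauchy--Kowalevsky Theorem gives a real analytic solution near $N\times\{0\}$ of
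\begin{equation}\label{general}
u_t=u_{x_1}\times\dots\times u_{x_{m-2}}\times u_s,\qquad u|_{t=0}=u_0.
\end{equation}
In the SL case, $\Omega(u_{x_1},\dots,u_{x_{m-2}},u_s,iv)=0$ when $v$ is one of $u_{x_j},u_s$. Hence $\partial_t\lrcorner\,u^*\omega=0$. The closed form $u^*\omega$ is then independent of $t$, and so vanishes. In both cases, therefore, $u$ is calibrated, and it is an immersion exactly where $u_{x_1},\dots,u_{x_{m-2}},u_s$ are independent. We identify $N$ with $N\times\{0\}$.

\begin{dfn}\label{fold}
A \emph{fold} is a compact hypersurface $Z=\{(s-s_0)^2=p(x)\}$ in $N$, where $p$ is real analytic and $dp\neq0$ on $\{p=0\}$, such that $u_0$ has the same value at the two points $(x,s_0\pm\sqrt{p(x)})$. We call these points \emph{partners} if $p(x)>0$. The \emph{edge} of $Z$ is $E=Z\cap\{p=0\}$.

Near a point of $E$, replace $x$ by real analytic coordinates $(z,y)\in\R^{m-3}\times\R$ with $y=p(x)$, and write $s$ for $s-s_0$. Give $z,y$ weight 2 and $s,t$ weight 1, and let $O(k)$ denote terms of weight at least $k$. The fold is \emph{standard} if such coordinates can be chosen so that at each $c\in E$, after translating $z$ to vanish at $c$,
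\begin{equation}\label{standard}
u_0=u_0(c)+\rho R\,(Lz,\ y,\ s^2,\ s^3-ys)+O(4).
\end{equation}
Here the vector in brackets lies in $\R^m\subseteq\C^m$, $\rho>0$, $L\in{\rm GL}(m-3,\R)$, and $R$ lies in $\G_2$ or ${\rm O}(m)$. We require $\rho,L,R$ to depend continuously on $c$, locally on $E$.
\end{dfn}

In these coordinates \eqref{general} becomes $u_t=\mu\,u_{z_1}\times\dots\times u_y\times u_s$, where $\mu=\mu(z,y)$ is nowhere zero. We \emph{normalize at $c$} by replacing $u$ with $\rho^{-1}R^{-1}(u-u(c))$, replacing $z$ with $Lz$, and multiplying $t$ by a nonzero constant so that $\mu(c)=1$. Put $\sigma=s+it$. The calculation in \S\ref{model} shows that then $u=U_2+U_3+O(4)$, where
\begin{equation}\label{U}
\begin{split}
U_2&=\big(z,\ y,\ \Re\sigma^2,\ i\Im\sigma^2\big),\\
U_3&=\big(0,\ \tfrac{2i}3\Im\sigma^3,\ -i\Im(\sigma^3-y\sigma),\ \Re(\sigma^3-y\sigma)\big).
\end{split}
\end{equation}
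The image of $U_2$ is the calibrated plane $\Pi=\R^{m-1}\oplus i\R$, and $U_3$ takes values in $\Pi^\perp$. For $q=(z,y,\sigma)$ let $\|q\|^2=|z|+|y|+|\sigma|^2$. Then
\begin{equation}\label{size}
\kappa^{-1}\|q\|^2\leq|u(q)|\leq\kappa\|q\|^2\qquad\text{for $\|q\|\leq\kappa^{-1}$,}
\end{equation}
where $\kappa$ may be taken locally independent of $c$.

Returning to the original coordinates, put $\Pi_c=R\,\Pi$ for $c\in E$. At a point $c$ where $u_0$ is an immersion, let $\Pi_c$ be the image of $du_c$. In either case $u(q)\neq u(c)$ for $q\neq c$ near $c$, and every limiting direction of $u(q)-u(c)$ as $q\to c$ lies in $\Pi_c$.

\begin{prop}\label{embed}
Let $Q\subseteq N$ be a compact set containing finitely many disjoint standard folds. Suppose that:
\begin{itemize}
\item[\rm(i)] $u_0$ is an immersion at each point of $Q$ not on an edge;
\item[\rm(ii)] $\Pi_c\neq\Pi_{c'}$ whenever $c,c'$ are partners;
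\item[\rm(iii)] $\Pi_c\cap\Pi_{c'}=0$ for all other pairs $c\neq c'$ in $Q$ with $u_0(c)=u_0(c')$.
\end{itemize}
Then $Q$ has a neighbourhood in $N\times\R$ on which $u$ is an immersion away from the edges, and in which any two distinct points with the same image lie in $Q$.
\end{prop}

\begin{proof}
We start with an observation. Let $v_j\to v$ in $C^1$ near two points $q,q'$, and suppose that the images of $dv_q$ and $dv_{q'}$ span a space of dimension $m+2$. Let $D$ be an $(m-2)$-fold through $(q,q')$ in $\R^m\times\R^m$ on which every map $F_j(\xi,\xi')=v_j(\xi)-v_j(\xi')$ vanishes. The derivative of $\lim F_j$ at $(q,q')$ has kernel of dimension $m-2$, which must be the tangent space of $D$. So, for large $j$, $|F_j|$ is at least a fixed multiple of the distance to $D$ on a fixed neighbourhood of $(q,q')$. In particular, $F_j$ vanishes there only on $D$.

Next consider the model $U=U_2+U_3$. Up to a linear change of the target, its nonzero components are
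\begin{equation*}
z,\quad y,\quad\sigma^2,\quad\sigma(\sigma^2-y),\quad\Im\sigma^3.
\end{equation*}
It is an immersion unless $y=\sigma=0$. Two distinct points with the same image must be $(z,y,\pm\sigma)$ with $\sigma\neq0$, $\sigma^2=y$ and $\sigma^3$ real. Then $\sigma$ is real and the points are partners. Near them, the two sheets are the graphs of $\pm U_3$ over $\Pi$. As $\sigma(\sigma^2-y)$ has rank 2 there, the tangent planes meet in dimension exactly $m-2$.

We now show that, near a point $c$ of an edge $E$, only partners have the same image. Suppose that $q_j\neq q_j'$ tend to $c$, have the same image and are not partners. Normalize at the point of $E$ with the same $z$-coordinate as $q_j$. This preserves the equations $y=s^2$, $t=0$ of the fold. Put $\lambda_j=\|q_j\|$. By \eqref{size}, $\lambda_j>0$ and $\|q_j'\|\leq\kappa\lambda_j$.

Divide each source coordinate of weight $k$ by $\lambda_j^k$, and divide the components of $u$ in $\Pi$ and $\Pi^\perp$ by $\lambda_j^2$ and $\lambda_j^3$ respectively. The resulting maps converge to $U$ in $C^1$ on compact sets, and they all identify the same pairs of partners. Along a subsequence the rescaled points converge to points $q,q'$ with $U(q)=U(q')$. Here $q$ has $z=0$ and $\|q\|=1$, so it is not on the edge. If $q=q'$, this contradicts the fact that $U$ is an immersion at $q$. Otherwise $q,q'$ are partners, and we contradict the observation, with $D$ the set of pairs of partners. The same rescaling shows that $u$ is an immersion near $c$ away from $E$.

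By (i), $u$ is therefore an immersion near $Q$ away from the edges. Finally, let $q_j\neq q_j'$ have the same image and converge to $c,c'\in Q$. If $c=c'$, then $c$ is on an edge by (i), and $q_j,q_j'$ are eventually partners. If $c,c'$ are partners, then $\Pi_c$ and $\Pi_{c'}$ are distinct and share an $(m-2)$-plane. Distinct calibrated planes cannot share an $(m-1)$-plane, so the observation again shows that $q_j,q_j'$ are eventually partners. In the remaining case, (iii) and the remark on limiting directions give $q_j=c$ and $q_j'=c'$ for large $j$.
\end{proof}

\subsection{Main Results}

The first result is a converse to Almgren's bound for subanalytic sets. Cusps, tangencies and vertices of any valence are allowed.

\begin{thm}\label{main}
Let $\Gamma\subseteq\R^7$ be a nonempty compact subanalytic set. There is a compactly supported area-minimizing 3-current $T$ in $\R^7$, with real analytic boundary and $\Sing T=\Gamma$, if and only if $\dim\Gamma\leq1$. In that case $T$ can be taken to be associative and ruled.
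\end{thm}

\begin{proof}
Necessity is Almgren's theorem. Suppose that $\dim\Gamma\leq1$. By Theorem \ref{suban}, $\Gamma$ is the disjoint union of a finite set and a set $\gamma(C)$, where $C$ is a finite union of circles and $\gamma$ is real analytic and nonconstant on each of them. We include every circle in $C$ twice.

The directions of the nonzero vectors $\gamma(s)-\gamma(s')$ and $\gamma'(s)$ depend on at most two parameters. So the associative planes containing one of them depend on at most $2+4<8$ parameters. Choose an associative plane $A$ containing none, and let $\beta$ be the component of $\gamma$ in $A^\perp$. Then $\beta(s)=\beta(s')$ implies $\gamma(s)=\gamma(s')$, and $\beta'(s)=0$ implies $\gamma'(s)=0$.

Take $\nu$ from Proposition \ref{generic} and $u=r\phi+\psi$ from Proposition \ref{evolve}. Restrict $u$ to the union of solid tori $W=\{r^2+t^2\leq\delta^2\}$, with $\delta$ small. Let $Z=\{r=t=0\}$, so that $u(Z)=\gamma(C)$.

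Suppose that two distinct points $(r,\sigma),(r',\sigma')$ of $W$ have the same image. Then $\sigma\neq\sigma'$ and $Y(\sigma)=Y(\sigma')$, so $\sigma,\sigma'\in C$ by Proposition \ref{generic}(b). It follows that $\gamma(\sigma)=\gamma(\sigma')$, and hence $r\nu(\sigma)=r'\nu(\sigma')$. Distinct points of an open hemisphere are linearly independent, so $r=r'=0$. Thus both points lie in $Z$.

The map $u$ is an immersion wherever $Y_s\neq0$. Since $Y_t=\phi\times Y_s$, Proposition \ref{generic}(a) shows that $Y_s$ vanishes only at points of $C$ where $\beta'=0$. There $\gamma'=0$ and $u_s=r\nu'$, which is not in $\R\nu$ unless $r=0$. So $u$ is an immersion away from $Z$.

If $\gamma'(s)\neq0$, the tangent plane at $(0,s)$ meets $A$ in the line $\R\nu(s)$. These lines differ for the two copies of each circle. By Proposition \ref{criterion}, $u_\#[W]$ has singular set $\gamma(C)$.

For small $\delta$, the set $u(W)$ misses the remaining points of $\Gamma$. At each of these, add two small associative discs meeting only at their centre, for example discs parallel to an SL plane $\Pi\subseteq\C^3$ and to $e^{2\pi i/3}\Pi$.
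\end{proof}

These currents are sums of several pieces. The next theorem shows that one piece is enough. Every finite graph without isolated vertices is homeomorphic to a set $\Gamma$ to which it applies.

\begin{thm}\label{ball}
Let $\gamma_1,\dots,\gamma_k:[-1,1]\to\R^7$ be real analytic embeddings, any two of which have different tangent lines wherever they meet. Let $\Gamma$ be the union of their images. There is a real analytic calibrated map $u$ from a closed 3-ball $W$ to $\R^7$ such that $u_\#[W]$ is bounded by an embedded real analytic 2-sphere, has singular set $\Gamma$, and has connected regular set.
\end{thm}

\begin{proof}
Let $Q=[-1-\delta,1+\delta]\times[1,3k+2]$, with $\delta$ so small that the $\gamma_j$ extend analytically past $\pm(1+\delta)$. Put $f_j=x^2+(s-3j)^2-1$. The circles $Z_j=\{f_j=0\}$ are disjoint and lie inside $Q$; call their union $Z$. Consider the initial data
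\begin{equation*}
u_0=\sum_j\gamma_j(x)\prod_{l\neq j}\frac{f_l^2}{f_j^2+f_l^2}+f_1\cdots f_k\,P(x,s),
\end{equation*}
where $P:\R^2\to\R^7$ is a polynomial map. Near $Z_j$ we have $u_0=\gamma_j(x)+f_jG_j$ with $G_j$ analytic, so $Z_j$ is a fold with $p=1-x^2$. Prescribing the 1-jet of $G_j$ at a point of $Z_j$ is equivalent to prescribing that of $P$.

Let $F\subseteq Z$ be the finite set of points mapped to an endpoint of an arc or to a point of two arcs. At a point $c$ of the edge of $Z_j$, choose $\rho>0$ and $R\in\G_2$ with $\rho R(1,1,0)=d\gamma_j/dy$, and prescribe $G_j=\rho R(0,1,s)$ to first order. Then \eqref{standard} holds. By varying $R$ we can make $\Pi_c$ any associative plane containing the tangent line of $\gamma_j$. At the other points of $F$ we have the same freedom, by choosing the value of $G_j$. Using Proposition \ref{planes}, fix the 1-jets of $P$ on $F$ so that conditions (i)--(iii) of Proposition \ref{embed} hold for points of $F$.

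Now let $P$ range over the polynomials of a fixed large degree with these 1-jets. Their 1-jets at any two further points are arbitrary. The following conditions on $P$ therefore have the stated codimensions:
\begin{itemize}
\item $u_0(c)=u_0(c')$, for given $c\notin Z$ and $c'\neq c$: codimension 7;
\item $du_0$ is not injective at a given $c\notin F$: codimension 6;
\item $u_0$ is an immersion at given partners $c,c'\notin F$ and $\Pi_c=\Pi_{c'}$: codimension at least 4.
\end{itemize}
The points involved depend on 4, 2 and 1 parameters respectively. By Sard's theorem, for almost every $P$ none of these conditions holds anywhere in $Q$. Distinct points with the same image are then partners or lie in $F$, so Proposition \ref{embed} applies.

Let $W=\{X^{2l}+S^{2l}+(t/\epsilon)^2\leq1\}$, where $X,S$ are the affine coordinates identifying $Q$ with $[-1,1]^2$. For large $l$ this ball contains $Z$ in its interior. For small $\epsilon$, the map $u|_W$ is an immersion away from $Z$ and identifies only points of $Z$. Proposition \ref{criterion} shows that the singular set is $u(Z)=\Gamma$. The regular set is connected because $Z$ has codimension two.
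\end{proof}

Our last result in this section holds in every dimension. By a \emph{compact analytic domain} we mean a compact set $\{x\in V:p(x)\geq0\}$, where $p$ is real analytic on an open set $V$ and $dp\neq0$ on $\{p=0\}$.

\begin{thm}\label{domain}
Let $m\geq3$. Every compact analytic domain $K\subseteq\R^{m-2}\subseteq\C^m$ is the singular set of a compactly supported SL current in $\C^m$ with real analytic boundary.
\end{thm}

\begin{proof}
Dividing $p$ by $(p^2+|\nabla p|^2)^{1/2}$, we may assume that $|\nabla p|=1$ on $\partial K$. Let $e_1,\dots,e_m$ be the standard basis of $\R^m$, put $f=s^2-p(x)$, and define
\begin{equation*}
u_0(x,s)=x+\tfrac12f\,\big(\nabla p+e_{m-1}+\sqrt2\,s\,e_m\big).
\end{equation*}
Then $Z=\{f=0\}$ is a fold with image $K$. Take local coordinates $z$ on $\partial K$, and extend them to be constant on the normal lines. On $\partial K$ the vector $\partial x/\partial y=\nabla p$ is orthogonal to each $\partial x/\partial z_j$. At a point $c$ of the edge,
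\begin{equation*}
u_0=u_0(c)+\sum_jz_j\frac{\partial x}{\partial z_j}+y\,\frac{\nabla p-e_{m-1}}2+s^2\,\frac{\nabla p+e_{m-1}}2+(s^3-ys)\frac{e_m}{\sqrt2}+O(4),
\end{equation*}
with all derivatives evaluated at $c$. So the fold is standard, with $\rho=1/\sqrt2$.

At a point $c\in Z$ with $s\neq0$, the map $u_0$ is an immersion and $u_t\in i\R^m$. Hence
\begin{equation*}
\Pi_c\cap\R^m=\R^{m-2}\oplus\R\,(e_{m-1}+\sqrt2\,s\,e_m),
\end{equation*}
which changes when $s$ is replaced by $-s$. Proposition \ref{embed} therefore applies with $Q=Z$. Restrict $u$ to the tube $\{f^2+t^2\leq\epsilon^2\}$ about $Z$, for small $\epsilon$, and use Proposition \ref{criterion}.
\end{proof}

\section{Examples}\label{exs}

We now construct examples without boundary. The facts we use about dimensions of semialgebraic sets may be found in \cite{BCR}.

\subsection{A Special Lagrangian 3-fold Singular along a Segment}

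Write points of $\C^3$ as $x+iy$ with $x,y\in\R^3$. Let $\Sigma=\{(a,b)\in\C^2:a^2+b^2=1\}$, and define $X:\Sigma\to\R^3$ by
\begin{equation*}
X(a,b)=\big(\tfrac13\Im a^3,\ \tfrac13\Im b^3,\ \tfrac12\Re a^2\big).
\end{equation*}
This is Henneberg's minimal surface. It meets itself along a segment and along some unbounded curves. We choose the translation term $\psi$ in its normal bundle so that only the segment survives.

\begin{thm}\label{segment}
The set
\begin{equation*}
H=\{X(a,b)+iy:(a,b)\in\Sigma,\ y\in\R^3,\ ay_1-by_2+iy_3=a^3-b^3\}
\end{equation*}
is the support of a ruled, semialgebraic SL current in $\C^3$ without boundary. Its singular set is the line segment
\begin{equation*}
I=\{(0,0,\tfrac12\lambda)+i(\lambda,1-\lambda,0):0\leq\lambda\leq1\}.
\end{equation*}
\end{thm}

\begin{proof}
The vector $\xi=(-ia,ib,1)$ is null and nonzero, and $dX=\Re(\xi\,a\,da)$. So $X$ is a conformal minimal immersion where $ab\neq0$. The equation for $y$ reads $g(\xi,y)=-i(a^3-b^3)$, and so defines an affine line. The solutions $(a,b,y)$ thus form a connected real analytic 3-manifold $\tilde H$, with a map $X+iy$ onto $H$.

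Let $h=\frac15\Im(a^5+b^5)$, a harmonic function on $\Sigma$. Where $ab\neq0$, the equation for $y$ says that $g(y,dX)=dh$. So $y=\nabla h+r\nu$ with $r\in\R$, where $\nu$ is the unit normal of $X$. The tangent plane there is spanned by $i\nu$ and the vectors $v+iSv$, for $v$ tangent to $X$, where $S=\nabla^2h+r\,d\nu$ is symmetric and trace-free. This plane is Lagrangian, and $\det(1+iS)>0$, so it is calibrated by $\Im\Omega$.

The map is invariant under the free involution $(a,b,y)\mapsto(-\bar a,-\bar b,y)$, which preserves the pullback of $\Im\Omega$ and hence the orientation. So it descends to a calibrated map $u$ on the quotient. There is also a symmetry exchanging $a$ with $b$ and $y_1$ with $y_2$, and reversing $y_3$.

For any $w\in\C$, with $R=|w|^2$ and $q=\Re w^2$, we have
\begin{equation}\label{cube}
2(\Im w^3)^2=(R-q)(R+2q)^2.
\end{equation}
For fixed $q>0$, the right side is strictly increasing in $R\geq q$. At least one of $\Re a^2$ and $\Re b^2$ is positive. We draw three conclusions. First, $X$ is proper, and hence so is $u$. Second, $X(a,b)$ determines $a^2$ up to conjugation. Third, if $a^3$ and $b^3$ are real then $a^2$ and $b^2$ are real, and so $a$ and $b$ are real.

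Suppose that $(a,b,y)$ and $(a',b',y)$ have the same image and are distinct in the quotient. Using the involution, we may assume that $a'=\pm a$ and $b'=\pm b$. If $(a',b')=(-a,-b)$, then $a^3$ and $b^3$ are real, so $a$ and $b$ are real and the points agree in the quotient. By symmetry we may therefore take $a'=-a\neq0$ and $b'=b$.

Subtracting the two equations for $y$ gives $y_1=a^2$. As $a^3$ is also real, $a$ is real. If $b^2\leq0$ the points again agree in the quotient. So $b$ is real and nonzero, and then $y=(a^2,b^2,0)$. The common image is thus an interior point of $I$. Conversely, every interior point arises in this way. The two tangent planes there are different, since they meet $i\R^3$ in the lines spanned by $i(b,\pm a,0)$.

It remains to examine the points where $ab=0$, and by symmetry we may work near $(a,b)=(0,1)$. There $(a,y_1)$ are coordinates on $\tilde H$, and
\begin{equation*}
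X=O(|a|^2),\qquad y_2-iy_3=1+ay_1+O(|a|^2).
\end{equation*}
So $u$ is an immersion except at $a=y_1=0$, which maps to an endpoint of $I$. Proposition \ref{criterion} completes the proof.
\end{proof}

We record two further properties of $H$.

First, $H$ meets the line containing $I$ only in $I$. Indeed, at such a point $a^3$ and $b^3$ are real, so $a$ and $b$ are real and $0\leq x_3\leq\frac12$.

Second, at each point of $I$ the limiting directions of secants of $H$ lie in at most two SL planes, each containing the direction of $I$. This is clear at interior points. At the endpoint $\lambda=0$, give $a$ weight 1 and $y_1$ weight 2. Then, up to terms of weight at least 3,
\begin{equation*}
x=\tfrac12(0,-\Im a^2,\Re a^2),\qquad y-(0,1,0)=(y_1,-\Re a^2,\Im a^2).
\end{equation*}
So the limiting directions lie in the SL plane $\{x_1=0,\ y_2=-2x_3,\ y_3=-2x_2\}$. The other endpoint follows by symmetry.

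\subsection{Polygonal Graphs}

By a \emph{polygonal graph} we mean a finite union of points and compact line segments. Every finite graph is homeomorphic to one.

\begin{thm}\label{polygon}
\begin{itemize}
\item[\rm(a)] Every polygonal graph $\Gamma\subseteq\C^3$ is the singular set of a compactly supported SL current with real analytic boundary.
\item[\rm(b)] Every polygonal graph $\Gamma\subseteq\R^7$ is the singular set of a semialgebraic associative current without boundary.
\end{itemize}
\end{thm}

\begin{proof}
Let $I_1,\dots,I_k$ be the maximal segments in $\Gamma$. Any two which meet do so at one point and have different directions. Applying to $H$ a dilation, a translation and an element of $\SU(3)$ or $\G_2$, we obtain $H_j$ with singular set $I_j$. We may still move $H_j$ by the group $G_j$ of motions which preserve the calibration and fix pointwise the line $L_j\supseteq I_j$. We take $G_j\cong\SU(2)$ in (a) and $G_j\cong\SU(3)$ in (b).

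(a) By Proposition \ref{planes}, we can move the $H_j$ so that, at each point of $I_j\cap I_l$ with $j\neq l$, the planes just described for $H_j$ are transverse to those for $H_l$. Such a point is then isolated in $H_j\cap H_l$. Intersect each $H_j$ with a thin solid ellipsoid containing $I_j$ in its interior, whose boundary is transverse to $H_j$. If the ellipsoids are close enough to the segments, the pieces meet only at the points of $I_j\cap I_l$. Take their sum, and add two discs at each isolated point as in Theorem \ref{main}.

(b) The orbits of $G_j$ off $L_j$ are 5-spheres. They are fibres of the map $\pi_j:\R^7\to\R^2$ given by position along $L_j$ and squared distance from $L_j$. The real analytic map $\tilde H\to\R^2$ induced by $\pi_j$ has rank 2 at points of a sheet close to, but not on, the interior of $I_j$. Since $\tilde H$ is connected, its critical set is semialgebraic of dimension at most 2. Hence each orbit meets $H_j$ in dimension at most 2, and all but finitely many meet it in dimension at most 1.

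For $w\notin\Gamma$ consider the set $\{R\in G_j:w\in RH_j\}$. It is empty if $w\in L_j$, because $H_j\cap L_j=I_j$. Otherwise it has codimension at least 3 in $G_j$, and codimension at least 4 unless $w$ lies in a fixed set of dimension at most 5.

For each isolated point of $\Gamma$, add two associative planes through it to the list of the $H_j$. For these let $G_j\cong\G_2$ act by rotations about that point. The corresponding codimension is then $6-2=4$.

For $j\neq l$ it follows that the semialgebraic set
\begin{equation*}
\{(w,R_j,R_l):w\notin\Gamma,\ w\in R_jH_j\cap R_lH_l\}
\end{equation*}
has dimension at most $\dim(G_j\times G_l)+\max\{7-8,\ 5-6\}$. Its projection to $G_j\times G_l$ therefore has measure zero. So for almost every choice of the $R_j$, the sets $R_jH_j$ are pairwise disjoint away from $\Gamma$. By Proposition \ref{criterion}, the sum of the corresponding currents has singular set $\Gamma$.
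\end{proof}

\appendix
\section{Appendix}

\subsection{Calculating the Model at an Edge}\label{model}

We prove \eqref{U}. Let $u$ be normalized at $c$, and put
\begin{equation*}
u^\lambda(z,y,s,t)=\lambda^{-2}u(\lambda^2z,\lambda^2y,\lambda s,\lambda t).
\end{equation*}
Then $u^\lambda$ solves the same equation with $\mu=1+O(\lambda^2)$. Its initial data are
\begin{equation*}
(z,y,s^2,0)+\lambda\,(0,0,0,s^3-ys)+O(\lambda^2).
\end{equation*}
Each Taylor coefficient of a solution is a polynomial in those of $\mu$ and of the initial data. So $u^\lambda$ contains no negative powers of $\lambda$, which means that $u$ has no terms of weight less than 2. Its part of weight 2 is the unique solution of the equation with $\mu=1$ and data $(z,y,s^2,0)$. Its part of weight 3 is the unique solution of the linearized equation with data $(0,0,0,s^3-ys)$.

In the associative case, the SL solution with $\mu=1$ and data $(y,s^2,s^3-ys)$ is Lagrangian, so it also solves the associative equation. It is therefore enough to treat the SL case. Since $\partial U_2/\partial z_j=e_j$ and $\partial U_3/\partial z_j=0$, we may also take $m=3$. Then $v\times w=i\,\overline{v\wedge w}$, where $\wedge$ denotes the complex bilinear extension of the usual vector product on $\R^3$.

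We have $(U_2)_y=e_1$ and $(U_2)_s=(0,2s,2it)$, so
\begin{equation*}
(U_2)_y\times(U_2)_s=(0,-2t,2is)=(U_2)_t.
\end{equation*}
Let $V=(iV_1,iV_2,V_3)$, where the $V_j$ are real and $V_1$ is independent of $y$. The linearized equation $V_t=e_1\times V_s+V_y\times(U_2)_s$ becomes
\begin{equation*}
(V_1)_t=-2t(V_2)_y-2s(V_3)_y,\qquad(V_2)_t=-(V_3)_s,\qquad(V_3)_t=(V_2)_s.
\end{equation*}
The last two equations say that $V_3-iV_2$ is holomorphic in $\sigma$, so they hold for $V_3-iV_2=\sigma^3-y\sigma$. The first then reads $(V_1)_t=2s^2-2t^2$, which holds for $V_1=\frac23\Im\sigma^3$. This $V$ has the required initial data and equals $U_3$.

\begin{thebibliography}{99}

\bibitem{Alm} F.~J. Almgren, {\it Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{BM} E. Bierstone and P.~D. Milman, Semianalytic and subanalytic sets, {\it Publ. Math. IH\'ES} {\bf 67} (1988).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.

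\bibitem{Bor} A. Borisenko, Ruled special Lagrangian surfaces, in {\it Minimal Surfaces}, Adv. Soviet Math. {\bf 15}, Amer. Math. Soc., 1993.

\bibitem{CHS} L. Caffarelli, R. Hardt and L. Simon, Minimal surfaces with isolated singularities, {\it Manuscripta Math.} {\bf 48} (1984).

\bibitem{DS} C. De Lellis and E. Spadaro, Regularity of area minimizing currents III: blow-up, {\it Ann. of Math.} {\bf 183} (2016).

\bibitem{DG} B. Dimler and F. Gaia, Special Lagrangians with multiple isolated singularities, arXiv:2607.26302.

\bibitem{HL} R. Harvey and H.~B. Lawson, Calibrated geometries, {\it Acta Math.} {\bf 148} (1982).

\bibitem{IKM} M. Ionel, S. Karigiannis and M. Min-Oo, Bundle constructions of calibrated submanifolds in $\R^7$ and $\R^8$, {\it Math. Res. Lett.} {\bf 12} (2005).

\bibitem{Joyce1} D.~D. Joyce, Constructing special Lagrangian $m$-folds in $\C^m$ by evolving quadrics, {\it Math. Ann.} {\bf 320} (2001).

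\bibitem{Joyce2} D.~D. Joyce, Evolution equations for special Lagrangian 3-folds in $\C^3$, {\it Ann. Global Anal. Geom.} {\bf 20} (2001).

\bibitem{Joyce3} D.~D. Joyce, Ruled special Lagrangian 3-folds in $\C^3$, {\it Proc. London Math. Soc.} {\bf 85} (2002).

\bibitem{KL} S. Karigiannis and N.~C.-H. Leung, Deformations of calibrated subbundles of Euclidean spaces via twisting by special sections, {\it Ann. Global Anal. Geom.} {\bf 42} (2012).

\bibitem{Liu1} Z. Liu, Every finite graph arises as the singular set of a compact 3-d calibrated area minimizing surface, {\it Comm. Pure Appl. Math.} {\bf 77} (2024).

\bibitem{Liu2} Z. Liu, On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities, to appear in {\it Ann. of Math.}; Part II, arXiv:2512.24859.

\bibitem{Lotay1} J. Lotay, Constructing associative 3-folds by evolution equations, {\it Comm. Anal. Geom.} {\bf 13} (2005).

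\bibitem{Lotay2} J. Lotay, 2-ruled calibrated 4-folds in $\R^7$ and $\R^8$, {\it J. London Math. Soc.} {\bf 74} (2006).

\bibitem{MP} R. Mazzeo and G.~J. Parker, Nonproduct minimal submanifolds with cylindrical tangent cones, arXiv:2610.20862.

\bibitem{Simon} L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$, {\it Ann. of Math.} {\bf 197} (2023).

\bibitem{Smale} S. Smale, An infinite dimensional version of Sard's theorem, {\it Amer. J. Math.} {\bf 87} (1965).

\end{thebibliography}

\end{document}
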